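\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb}

\begin{document}

\newcommand\OO{\mathcal O}
\newcommand\Z{\mathbb Z}
\newcommand\Aff{\mathbb A}
\newcommand\Proj{\mathbb P}
\newcommand\Der{\operatorname{Der}}
\newcommand\Hom{\operatorname{Hom}}
\newcommand\maj{\operatorname{maj}}
\newcommand\Wr{\operatorname{Wr}}
\newcommand\del{\partial}
\newcommand\fa{\mathfrak a}
\newcommand\gl{\mathfrak{gl}}
\newcommand\hL{\widehat{L}}
\newcommand\eps{\varepsilon}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\title[Invariant operators on jet modules]
{Invariant multilinear operators on jet modules}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study multilinear differential operators between jet modules that commute with all vector fields on a smooth variety. We prove that an invariant operator with $m$ arguments between irreducible tensor bundles has order at most $m^2(3m-1)/2$, regardless of the bundles and of the dimension. On a curve the bound is $m(3m-1)/2$, which is within a factor of $3$ of the best possible.

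We also classify the invariant operators on functions and $1$-forms on a curve, for any number of arguments. The operators on $m$ forms make up the graded regular representation of $S_m$. This proves the Hivert--Thi\'ery conjecture on $q$-harmonic polynomials for generic $q$ and at $q=1$, where it is a form of Wood's rational hit conjecture. It also gives the Schur decomposition of Demailly's invariant jet differentials of unrestricted order. Finally, we show that the Wronskian embedding problem has a negative answer.
\end{abstract}

\maketitle

\section{Introduction}

The exterior differential, the Lie derivative, the brackets of Schouten and Nijenhuis, and the Wronskian are given by the same formulas in all coordinate systems. Algebraically, they are homomorphisms of modules over the Lie algebra $V$ of vector fields. The problem of describing all such \emph{invariant operators} goes back to Veblen's address at the 1928 Congress \cite{Ve}; see the surveys \cite{Ki, GLS}.

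The modules involved are now well understood. Billig and Bouaziz \cite{BB} attach a sheaf of jet modules to every rational finite-dimensional representation of the Lie algebra $\hL_+$ of formal vector fields vanishing at the origin. Simple representations give the irreducible tensor bundles, from which Billig and Rocha \cite{BR} locally build all simple differentiable holonomic $AV$-modules. Invariant operators are not linear over functions, and much less is known about them.

With one argument, the only invariant operator of positive order between irreducible tensor bundles is the exterior differential \cite{Ru, Te, Ki}. Operators with two arguments were classified by Grozman \cite{Gr}, and have order at most $3$. On the line, Feigin and Fuchs \cite{FF2} treated skew-symmetric operators, and Bouarroudj \cite{Bo} treated operators with three arguments. Operators from vector fields to vector fields on the line are Lie polynomials \cite{DMS}; see also \cite{Mo}. Finite generation theorems for products of tensor modules \cite{FF1, FKK} limit the order once the modules are fixed. To our knowledge, no general bound depending only on the number of arguments was available, even on the line.

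Our first main result, Theorem \ref{main}, provides one. On a smooth variety of dimension $n$, an invariant operator with $m$ arguments between irreducible tensor bundles has order at most
$$\min(m,n)\,\frac{m(3m-1)}{2}.$$
For arbitrary jet modules there is an explicit correction term. To prove this, we let a vector field on the line depend on the $m$ points at which the arguments are evaluated. The action then factors through a Lie-Rinehart algebra of rank $2m+1$, introduced in Section \ref{LR}. We estimate its homology with coefficients in modules of delta functions.

For $1$-forms a smaller Lie-Rinehart algebra suffices, and we get an exact answer. Our second main result, Theorem \ref{forms}, shows that on a curve there are exactly $m!$ independent invariant operators from $m$ forms to densities. The number of those of order $d$ is the coefficient of $t^d$ in
\begin{equation}
\label{poinc}
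\prod_{k=1}^m \frac{1-t^k}{1-t}.
\end{equation}

This statement was conjectured in a different language. Wood \cite{W1, W2} studied the operators $\sum_i z_i^{k+1}\del/\del z_i$ as rational analogues of the Steenrod squares. His rational hit conjecture predicts that their cokernel on the polynomials divisible by $z_1\cdots z_m$ is the regular representation of $S_m$, with top degree $m(m+1)/2$. Hivert and Thi\'ery \cite{HT} extended the conjecture to a family depending on a parameter $q$, and partial results were obtained in \cite{HT, BGW, DM}. For generic $q$ the upper bound $m!$ follows by specialization, and the difficulty is to show that enough invariants exist. In Section \ref{hit} we prove these statements for all $q$ outside an explicit set of negative rational numbers. We also decompose Demailly's algebra of invariant jet differentials \cite{De}, with no restriction on the jet order; for computations in low jet orders see \cite{Me}.

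The last section is independent of the others. We use an invariant operator with five arguments to construct a nilpotent Lie algebra which satisfies all identities of vector fields on the line, but does not embed in a differential algebra with the Wronskian bracket. This answers the embedding problem discussed in \cite{PR, DMS}.

\section{Invariant operators}

Let $K$ be an algebraically closed field of characteristic $0$. We work in an \'etale chart of a smooth irreducible variety of dimension $n$, with uniformizing parameters $x_1,\ldots,x_n$, algebra of functions $A$, and $V=\Der A$.

Let $W$ be a finite-dimensional $\hL_+$-module. Vector fields vanishing to a sufficiently high order act on $W$ by zero, and the jet module $J^W=A\otimes W$ carries the action
\begin{equation}
\label{action}
f\frac{\del}{\del x_c}\,(g\otimes w)=f\frac{\del g}{\del x_c}\otimes w
+\sum_{s\in\Z_+^n\setminus\{0\}}\frac{1}{s!}\,g\,\frac{\del^s f}{\del x^s}\otimes
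\Big(X^s\frac{\del}{\del X_c}\Big)w .
\end{equation}
When $W$ is rational, these modules glue into a sheaf \cite{BB}. Our arguments are local and do not require rationality.

Denote by $L_+\subset\hL_+$ the subalgebra of polynomial vector fields, and by $L_1\subset L_+$ the ideal of fields with no linear part. A vector field with homogeneous coefficients of degree $k+1$ adds $k$ to the eigenvalues of the Euler field $\sum_c X_c\,\del/\del X_c$. Hence $W$ is a direct sum of submodules, on each of which these eigenvalues lie in one coset of $\Z$. For the same reason $L_1$ acts nilpotently. It therefore annihilates every simple module $W$, which is then a simple $\gl_n$-module.

The \emph{width} $\ell(W)$ of a non-zero module $W$ is the largest integer which is a difference of two eigenvalues of the Euler field on $W$. Simple modules have width $0$.

\begin{definition}
An invariant operator $B:J^{W_1}\times\ldots\times J^{W_m}\to J^{W_0}$ is a multilinear map given by a finite sum
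$$B(g_1\otimes w_1,\ldots,g_m\otimes w_m)=\sum_{s_1,\ldots,s_m\in\Z_+^n}
\del^{s_1}g_1\cdots\del^{s_m}g_m\; b_{s_1,\ldots,s_m}(w_1,\ldots,w_m)$$
with $b_{s_1,\ldots,s_m}\in A\otimes\Hom(W_1\otimes\ldots\otimes W_m,W_0)$, such that
\begin{equation}
\label{inv}
\eta B(u_1,\ldots,u_m)=\sum_{i=1}^m B(u_1,\ldots,\eta u_i,\ldots,u_m)\quad\text{for all }\eta\in V.
\end{equation}
Its order is the largest value of $|s_1|+\ldots+|s_m|$ with $b_{s_1,\ldots,s_m}\neq0$.
\end{definition}

Let $T(W)=K[X_1,\ldots,X_n]\otimes W$ be the jet module on $\Aff^n$, graded by the degree in $X$. The following reduction is standard (cf.\ \cite{Ki}).

\begin{lemma}
\label{symbol}
Invariant operators are in a linear bijection with homomorphisms of $L_+$-modules
$$\varphi:\ T(W_1)\otimes_K\ldots\otimes_K T(W_m)\to W_0 .$$
The order of an operator is the highest degree in which $\varphi$ is non-zero.
\end{lemma}

\begin{proof}
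Relation (\ref{inv}) for the fields $\del/\del x_c$ says that the coefficients of $B$ are constant. Assume this, fix a point $P$, and put $X_c=x_c-x_c(P)$. Let $\varphi(u_1\otimes\ldots\otimes u_m)$ be the value of $B(u_1,\ldots,u_m)$ at $P$. Up to factorials, the values of $\varphi$ on monomials are the coefficients of $B$.

The difference of the two sides of (\ref{inv}) is a differential operator in $\eta,u_1,\ldots,u_m$ with constant coefficients. It is zero if and only if it vanishes at $P$ for arguments polynomial in $X$. For constant $\eta$ this holds already, and for $\eta\in L_+$ it says that $\varphi$ is a homomorphism. Finally, every homomorphism $\varphi$ vanishes in high degrees, since it commutes with the Euler field.
\end{proof}

The graded dual of $T(W)$ is the Rudakov module associated with $W^*$. Thus for simple $W_0$ we are looking for the vectors killed by $L_1$ in a tensor product of $m$ Rudakov modules supported at one point.

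When $n=1$, a simple module $W$ is one-dimensional, with $X\frac{d}{dX}$ acting by a scalar $\lambda$. Then $J^W$ is the module of densities $g\,(dx)^\lambda$. A tensor product of $m$ such modules $T(W_i)$ is the space
$$R=K[z_1,\ldots,z_m],$$
on which $X^{k+1}\frac{d}{dX}$ acts by
\begin{equation}
\label{ek}
e_k=\sum_{i=1}^m\big(z_i^{k+1}\del_i+(k+1)\lambda_i z_i^k\big),\qquad \del_i=\frac{\del}{\del z_i}.
\end{equation}
We denote by $R_d$ the space of homogeneous polynomials of degree $d$.

\section{A Lie-Rinehart algebra of finite rank}
\label{LR}

Fix $\lambda_1,\ldots,\lambda_m\in K$ and an integer $d\geq0$. Put $\mu=d+\lambda_1+\ldots+\lambda_m$.

We regard $\xi\in wR[w]$ as a vector field $\xi\,\del/\del w$ depending on the parameters $z_1,\ldots,z_m$. We write $\xi'$ for its derivative in $w$, and $\xi(z_i)$ for its value at $w=z_i$. Define derivations of $R$ and of $R[w]$ by
$$a(\xi)=\sum_{i=1}^m\xi(z_i)\del_i,\qquad \widetilde\xi=\xi\frac{\del}{\del w}+a(\xi).$$
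The bracket $[\xi,\eta]=\widetilde\xi(\eta)-\widetilde\eta(\xi)$ and the anchor $a$ make $(R,wR[w])$ a Lie-Rinehart pair. It is the smash product of $R$ with the Lie algebra $wK[w]$: for $f,g\in R$ and $\alpha,\beta\in wK[w]$ we have
\begin{equation}
\label{smash}
[f\alpha,g\beta]=fg\,[\alpha,\beta]+f\,a(\alpha)(g)\,\beta-g\,a(\beta)(f)\,\alpha .
\end{equation}

Let $D$ be the algebra of differential operators on $R$. Define $\rho:wR[w]\to D$ by
\begin{equation}
\label{rho}
\rho(\xi)=\sum_{i=1}^m\Big(\del_i\circ\xi(z_i)+(\lambda_i-1)\,\xi'(z_i)\Big)-\mu\,\xi'(0).
\end{equation}
Then $\rho(w^{k+1})=e_k$ for $k\geq1$, and $\rho(w)=e_0-\mu=\sum_i z_i\del_i-d$. For $f\in R$ we have
\begin{equation}
\label{right}
\rho(f\xi)=\rho(\xi)\circ f,\qquad [\rho(\xi),f]=a(\xi)(f),\qquad [\rho(\xi),\rho(\eta)]=\rho([\xi,\eta]).
\end{equation}
The first two relations are immediate. The third holds on $wK[w]$, since $[e_k,e_l]=(l-k)e_{k+l}$, and follows in general from the first two and (\ref{smash}).

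Let $\Pi=\prod_{i=1}^m(w-z_i)$.

\begin{lemma}
\label{quot}
The bracket, the anchor and the map $\rho$ descend to
$$\fa=wR[w]\big/\,w^2\Pi^2R[w],$$
which is a free $R$-module of rank $2m+1$.
\end{lemma}

\begin{proof}
We have $\widetilde\xi(w)=\xi$ and $\widetilde\xi(w-z_i)=\xi-\xi(z_i)$. So $\widetilde\xi$ preserves the ideals $(w)$, $(w-z_i)$ and their products. If $\eta$ is divisible by $w^2\Pi^2$, then $a(\eta)=0$ and $\rho(\eta)=0$. Moreover, $[\xi,\eta]=\widetilde\xi(\eta)-\eta\xi'$ is again divisible by $w^2\Pi^2$.
\end{proof}

Let $N$ be a $D$-module. By (\ref{right}), the Chevalley-Eilenberg differential
\begin{align*}
\delta(\xi_1\wedge\ldots\wedge\xi_j\otimes v)
&=\sum_{p}(-1)^p\,\xi_1\wedge\ldots\widehat{\xi_p}\ldots\wedge\xi_j\otimes\rho(\xi_p)v\\
&+\sum_{p<q}(-1)^{p+q}\,[\xi_p,\xi_q]\wedge\xi_1\wedge\ldots\widehat{\xi_p}\ldots\widehat{\xi_q}\ldots\wedge\xi_j\otimes v
\end{align*}
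is well defined on $C_j(N)=\Lambda^j_R\,\fa\otimes_R N$. This is Rinehart's complex \cite{Ri}, and we denote its homology by $H_j(N)$. Since $\fa$ is free over $R$, short exact sequences of $D$-modules give long exact sequences in homology. The operator $\rho(w)$ is zero on $R_d$ and invertible in all other degrees, so
\begin{equation}
\label{H0}
H_0(R)=R_d\Big/\sum_{k\geq1}e_kR_{d-k}.
\end{equation}

An element $\xi\in\fa$ acts on $C_j(N)$ by
$$\mathcal L_\xi(\omega\otimes v)=[\xi,\omega]\otimes v+\omega\otimes\rho(\xi)v .$$
Cartan's formula $\delta(\xi\wedge c)+\xi\wedge\delta c=-\mathcal L_\xi c$ shows that $\mathcal L_\xi$ is zero on homology. All of these formulas make sense over a localization $R'$ of $R$. If $N$ is an $R'$-module, then replacing $\fa$ with $R'\otimes_R\fa$ does not change the complex, and we may take $\xi$ in $R'\otimes_R\fa$.

\section{Delta functions and the bound on the order}

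Let $h_1,\ldots,h_M$ be a list of the linear forms $z_i$ and $z_i-z_k$, $i<k$. A \emph{flat} is a subspace of $\Aff^m$ defined by the vanishing of some of them. For a flat $Z$ of codimension $j$, let $\Delta_Z$ be the $D$-module of delta functions along $Z$, that is, the $j$-th local cohomology of $R$ with support in $Z$.

If $(t,y)$ are linear coordinates in which $Z$ is given by $y_1=\ldots=y_j=0$, then $\Delta_Z$ is the free $K[t]$-module on the monomials $y_1^{-b_1}\cdots y_j^{-b_j}$ with all $b_i\geq1$. For $Z=\Aff^m$ we get $R$. If a linear form $h$ is non-zero on $Z$, there is an exact sequence of $D$-modules
\begin{equation}
\label{seq}
0\to\Delta_Z\to\Delta_Z[h^{-1}]\to\Delta_{Z\cap\{h=0\}}\to0 .
\end{equation}

Let $\Delta_{Z,l}$ be the localization of $\Delta_Z$ at those of $h_1,\ldots,h_l$ which are non-zero on $Z$. The next proof adapts the usual Euler field argument of Gelfand-Fuks theory.

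\begin{lemma}
\label{local}
Let $d>m(3m-1)/2$. Then $H_j(\Delta_{Z,M})=0$ for every flat $Z$ and all $j\leq m$.
\end{lemma}

\begin{proof}
The flat $Z$ corresponds to a partition $\{1,\ldots,m\}=I_0\sqcup I_1\sqcup\ldots\sqcup I_s$, in which only $I_0$ may be empty. Its equations say that $z_i=0$ for $i\in I_0$, and that the variables in each of the other blocks are equal.

Put $t_0=0$, and for $p\geq1$ let $t_p$ be one of the variables $z_i$, $i\in I_p$. For each of the remaining variables put $y_i=z_i-t_p$, where $i\in I_p$. Then $t_1,\ldots,t_s$ and the $y_i$ are coordinates, and $Z$ is given by $y=0$. The $y_i$ are locally nilpotent on $\Delta_Z$, so inverting $h(t,y)$ on this module is the same as inverting $h(t,0)$. Thus $N=\Delta_{Z,M}$ is spanned by elements $f(t)\,y^{-b}$, where $f$ is a rational function and all $b_i\geq1$.

Let $R'$ be the localization of $R$ at all the forms $h_l$ which are non-zero on $Z$. Put $m_p=|I_p|$ and $\Pi_p=\prod_{i\in I_p}(w-z_i)$. By the Chinese remainder theorem,
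$$R'[w]/(w^2\Pi^2)=R'[w]/(w^2\Pi_0^2)\times\prod_{p=1}^s R'[w]/(\Pi_p^2).$$
The module $R'\otimes_R\fa$ is the ideal generated by $w$, and $w$ is invertible in the factors with $p\geq1$. Let $\xi_{p,k}$ be equal to $(w-t_p)^{k+1}$ in the $p$-th factor and to zero in the others. We obtain the following basis of $R'\otimes_R\fa$:
\begin{equation}
\label{basis}
\xi_{0,0},\ldots,\xi_{0,2m_0},\qquad \xi_{p,-1},\ldots,\xi_{p,2m_p-2}\quad(p=1,\ldots,s).
\end{equation}

Consider $\eps=\xi_{0,0}+\xi_{1,0}+\ldots+\xi_{s,0}$. Its anchor is $\sum y_i\,\del/\del y_i$, so in the $p$-th factor $\widetilde\eps(w-t_p)=w-t_p$. Hence $\widetilde\eps(\xi_{p,k})=(k+1)\xi_{p,k}$. For any $\eta$, the $q$-th component of $\widetilde\eta(\eps)$ is $\widetilde\eta(w-t_q)=\eta-\eta(t_q)$. Taking $\eta=\xi_{p,k}$, we find that $\widetilde\eta(\eps)$ equals $\xi_{p,k}$ for $k\geq0$ and is zero for $k=-1$. Therefore
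$$[\eps,\xi_{p,k}]=\max(k,0)\,\xi_{p,k}.$$
Number the elements of (\ref{basis}) from $0$ to $2m$ in the order listed. The eigenvalue of each element does not exceed its number. So a wedge product of at most $m$ of them has eigenvalue at most
$$2m+(2m-1)+\ldots+(m+1)=\frac{m(3m+1)}{2}.$$

Since $\eps'(z_i)=\eps'(0)=1$, formula (\ref{rho}) gives
$$\rho(\eps)=\sum\frac{\del}{\del y_i}\circ y_i-m-d .$$
Its eigenvalue on $f(t)\,y^{-b}$ is $\sum(1-b_i)-m-d\leq-m-d$.

We see that for $j\leq m$ the operator $\mathcal L_\eps$ is diagonalizable on $C_j(N)$, and its eigenvalues are integers not exceeding $m(3m-1)/2-d<0$. It is thus invertible on $H_j(N)$. By Cartan's formula it is also zero there.
\end{proof}

\begin{proposition}
\label{line}
For all $\lambda_1,\ldots,\lambda_m\in K$ and all $d>m(3m-1)/2$ we have $R_d=\sum_{k\geq1}e_kR_{d-k}$.
\end{proposition}

\begin{proof}
We pass from the strata to $\Aff^m$ as in the Cousin resolution. Let us show by descending induction on $l$ that $H_j(\Delta_{Z,l})=0$ for every flat $Z$, where $j$ is the codimension of $Z$. For $l=M$ this follows from Lemma \ref{local}.

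Let $l<M$. If $h_{l+1}$ vanishes on $Z$, then $\Delta_{Z,l}=\Delta_{Z,l+1}$. Otherwise put $Z'=Z\cap\{h_{l+1}=0\}$ and localize (\ref{seq}) to get
$$0\to\Delta_{Z,l}\to\Delta_{Z,l+1}\to N\to0 .$$
If one of the forms inverted in $\Delta_{Z,l}$ vanishes on $Z'$, then $N=0$. If none does, then $N=\Delta_{Z',l+1}$. In both cases the outer terms of the exact sequence
$$H_{j+1}(N)\to H_j(\Delta_{Z,l})\to H_j(\Delta_{Z,l+1})$$
vanish by induction.

For $Z=\Aff^m$ and $l=0$ we get $H_0(R)=0$. It remains to apply (\ref{H0}).
\end{proof}

Because this estimate does not depend on the weights $\lambda_i$, it carries over to any dimension.

\begin{theorem}
\label{main}
Let $W_0,\ldots,W_m$ be non-zero finite-dimensional $\hL_+$-modules. On a smooth variety of dimension $n$, every invariant operator $J^{W_1}\times\ldots\times J^{W_m}\to J^{W_0}$ has order at most
$$\min(m,n)\,\frac{m(3m-1)}{2}+\sum_{i=0}^m\ell(W_i).$$
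In particular, for simple $W_0,\ldots,W_m$ the order is at most $m^2(3m-1)/2$.
\end{theorem}

\begin{proof}
Put $r=\min(m,n)$ and $\kappa=m(3m-1)/2$. Let $\varphi\neq0$ be a homomorphism as in Lemma \ref{symbol}. Its domain is $S\otimes W$, where $W=W_1\otimes\ldots\otimes W_m$ and $S$ is the polynomial ring in the variables $X_{i,c}$, $1\leq i\leq m$, $1\leq c\leq n$.

Suppose first that all $W_i$ are simple. Then $X_1\frac{\del}{\del X_1}$ acts on $W_i$ by a diagonalizable operator $\Lambda_i$. Put $z_i=X_{i,1}$. By (\ref{action}), the field $X_1^{k+1}\frac{\del}{\del X_1}$ acts on $S\otimes W$ by
$$\sum_{i=1}^m\big(z_i^{k+1}\del_i+(k+1)z_i^k\Lambda_i\big).$$
Choose an eigenbasis in each $W_i$, and use the monomial basis in the variables $X_{i,c}$, $c\geq2$. This decomposes $S\otimes W$ into copies of $R$, on each of which these fields act by (\ref{ek}) with some weights $\lambda_i$. For $k\geq1$ they annihilate $W_0$. By Proposition \ref{line}, the space
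$$S'=\{f\in S\mid\varphi(f\otimes W)=0\}$$
contains every polynomial which is homogeneous of degree greater than $\kappa$ in $z_1,\ldots,z_m$.

Since $\varphi$ commutes with $\gl_n$, the space $S'$ is a $\gl_n$-submodule of $S$. By the Cauchy formula, the component $S_d$ is a sum of simple $\gl_n$-modules indexed by partitions $\alpha$ of $d$ with at most $r$ parts. Such a module contains a non-zero weight vector of degree $\alpha_1\geq d/r$ in $z_1,\ldots,z_m$. If $d>r\kappa$, this vector lies in $S'$, and so does the whole module. Thus $\varphi$ vanishes in all degrees $d>r\kappa$.

Now let the $W_i$ be arbitrary. Passing to direct summands, we may assume that the Euler eigenvalues on each $W_i$ lie in one coset of $\Z$. Choose composition series of $W_1,\ldots,W_m$, and take a minimal tuple of their terms on which $\varphi$ is non-zero. The restriction of $\varphi$ to this tuple factors through the top composition factors. Composing it with the projection of its image onto a simple quotient, we get a non-zero homomorphism for simple subquotients of $W_0,\ldots,W_m$.

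Let $\gamma_0,\ldots,\gamma_m$ be the Euler eigenvalues on these subquotients. By the first part of the proof, $\gamma_0-\gamma_1-\ldots-\gamma_m$ is an integer not exceeding $r\kappa$. If $\varphi$ is non-zero in degree $d$, then $d=\gamma'_0-\gamma'_1-\ldots-\gamma'_m$ for some Euler eigenvalues $\gamma'_i$ on $W_i$. Each $\gamma'_i-\gamma_i$ is an integer of absolute value at most $\ell(W_i)$, and the bound follows.
\end{proof}

\section{Operators on differential forms on a curve}

Put $\theta_i=z_i\del_i$. For $\nu=(\nu_1,\ldots,\nu_m)\in K^m$ consider
$$E_k=\sum_{i=1}^m(\theta_i+\nu_i)\circ z_i^k,\qquad Q(\nu)=R\Big/\sum_{k\geq1}E_kR .$$
For $\nu=(1,\ldots,1)$ these are the operators (\ref{ek}) with all $\lambda_i=1$. In this case the graded dual of $Q(\nu)$ is the space of invariant operators from $m$ forms to densities.

Let $\beta_d$ be the coefficient of $t^d$ in (\ref{poinc}), and let $\sigma_r\in R$ be the elementary symmetric polynomials. Recall that the power sums $p_1,\ldots,p_m$ form a regular sequence in $R$. The \emph{coinvariant algebra} $R/(p_1,\ldots,p_m)$ is a graded version of the regular representation of $S_m$, with Hilbert series (\ref{poinc}).

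When all $\lambda_i=1$, the terms $\xi'(z_i)$ drop out of (\ref{rho}). So a vector field acts by zero as soon as it is divisible by $w^2\Pi$. This leads to a complex of length $m$, a variant of the logarithmic de Rham complex, which forces invariant operators to exist.

\begin{lemma}
\label{lower}
For every $\nu\in K^m$ and every $d$ we have $\dim Q(\nu)_d\geq\beta_d$.
\end{lemma}

\begin{proof}
Consider $R\otimes\Lambda(\omega_1,\ldots,\omega_m)$ with the differential
$$\delta_\nu=\sum_{i=1}^m(\theta_i+\nu_i)\frac{\del}{\del\omega_i}.$$
Let $C$ be the $R$-subalgebra generated by the elements $v_k=\sum_i z_i^k\omega_i$, $k\geq1$. For $k>m$ we have $v_k=\sum_{r=1}^m(-1)^{r-1}\sigma_rv_{k-r}$. The elements $v_1,\ldots,v_m$ are independent over the field of fractions of $R$, by the Vandermonde determinant. Hence $C=R\otimes\Lambda(v_1,\ldots,v_m)$.

The derivation $\tau_k=\sum_i z_i^k\theta_i$ sends $v_l$ to $l\,v_{k+l}$, so it preserves $C$. For $f\in R$ the Leibniz rule gives
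$$\delta_\nu(f\,v_{k_1}\cdots v_{k_j})=\sum_{p=1}^j(-1)^{p-1}\big(E_{k_p}(f)+f\,\tau_{k_p}\big)
\big(v_{k_1}\cdots\widehat{v_{k_p}}\cdots v_{k_j}\big).$$
Thus $C$ is a subcomplex, and its zeroth homology is $Q(\nu)$. The differential preserves the degree in $z$, and $v_k$ has degree $k$. The part $C^{(d)}$ of degree $d$ is a finite-dimensional complex with Euler characteristic $\beta_d$, whose terms do not depend on $\nu$.

For $\nu=(q^{-1},\ldots,q^{-1})$ we have $q\,\delta_\nu=\sum_i(q\theta_i+1)\,\del/\del\omega_i$. At $q=0$ this differential is $R$-linear and sends $v_k$ to $p_k$. It then makes $C$ the Koszul complex of $p_1,\ldots,p_m$, which has no higher homology.

Vanishing of homology is an open condition. So the set of $\nu$ for which $C^{(d)}$ has no higher homology is a non-empty Zariski open subset of $K^m$. On this subset $\dim Q(\nu)_d=\beta_d$. The dimension of a cokernel can only increase under specialization, and the Lemma follows.
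\end{proof}

For the opposite inequality we use the descent monomials of Garsia and Stanton \cite{GS}, and adapt the usual straightening argument for them. Let $\pi\in S_m$. An index $r<m$ is a \emph{descent} of $\pi$ if $\pi(r)>\pi(r+1)$. The descent monomial of $\pi$ is
$$z_\pi=\prod_{r\text{ a descent of }\pi}z_{\pi(1)}\cdots z_{\pi(r)}.$$
Its degree is the major index $\maj(\pi)$. By MacMahon's theorem, exactly $\beta_d$ permutations have major index $d$.

For $I\subset\{1,\ldots,m\}$ and $b\in K^m$ we write $b_I=\sum_{i\in I}b_i$. We denote by $1_I$ the indicator vector of $I$.

\begin{theorem}
\label{forms}
Suppose that $\nu_I+k\neq0$ for every non-empty $I\subset\{1,\ldots,m\}$ and every integer $k\geq|I|$. Then the $m!$ descent monomials form a basis of $Q(\nu)$. If in addition $\nu_1=\ldots=\nu_m$, then $Q(\nu)$ is isomorphic to the coinvariant algebra as a graded $S_m$-module.
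\end{theorem}

\begin{proof}
By Lemma \ref{lower}, for the first claim it is enough to show that the descent monomials span $Q(\nu)$. For $1\leq r\leq m$ put
$$Y_r=\sum_{k=1}^r(-1)^{k-1}E_k\circ\sigma_{r-k}.$$
The image of $Y_r$ is zero in $Q(\nu)$. The polynomial $\sum_{k=1}^r(-1)^{k-1}z_i^k\sigma_{r-k}$ is the sum of the square-free monomials of degree $r$ which contain $z_i$. Therefore
\begin{equation}
\label{Y}
Y_r\,z^a=\sum_{|J|=r}(a_J+r+\nu_J)\,z^{a+1_J}.
\end{equation}

Order the monomials $z^b$ of a given degree by the value of $\sum_i b_i^2$, breaking ties lexicographically. To each $b$ attach the permutation $\pi$ with $b_{\pi(1)}\geq\ldots\geq b_{\pi(m)}$, in which indices with equal exponents are listed in increasing order. Consider the gaps $g_r=b_{\pi(r)}-b_{\pi(r+1)}$ for $r<m$, and $g_m=b_{\pi(m)}$. At a descent $g_r\geq1$. We have $z^b=z_\pi$ exactly when $g_r=1$ at all descents and $g_r=0$ elsewhere.

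Suppose that $z^b\neq z_\pi$. Then for some $r$ either $g_r\geq2$, or $g_r=1$ and $r$ is not a descent. Let $I=\{\pi(1),\ldots,\pi(r)\}$ and $a=b-1_I$. The vector $a$ is non-negative, and its permutation is again $\pi$.

The sum of squares of the entries of $a+1_J$ is $\sum_i a_i^2+2a_J+r$. It is maximal when $J$ selects $r$ largest entries of $a$. Among such sets, $I$ is the one which resolves ties in favour of the smallest indices. So $z^b$ is the largest monomial in (\ref{Y}), and its coefficient $a_I+r+\nu_I$ is non-zero by assumption. Thus in $Q(\nu)$ the monomial $z^b$ is a combination of smaller ones. By induction, the descent monomials span.

For the second claim, consider the $S_m$-equivariant operators $\sum_i(\alpha\theta_i+\gamma)\circ z_i^k$, parametrized by $(\alpha:\gamma)\in\Proj^1$. In degree $d$, the multiplicity of each simple $S_m$-module in their common cokernel is at least its generic value. The generic dimension is at least $\beta_d$, by Lemma \ref{lower}. At the points $(1:\nu_1)$ and $(0:1)$ the dimension equals $\beta_d$, so at both points all multiplicities are generic. The cokernels there are $Q(\nu)$ and the coinvariant algebra.
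\end{proof}

\begin{corollary}
\label{curve}
Let $n=1$.

(1) The space of invariant operators from $m$ differential $1$-forms to densities of weight $m+d$ has dimension $\beta_d$, and these operators have order $d$. No other weights occur.

(2) The space of invariant operators from $m$ functions to densities is the direct sum, over the subsets $I\subset\{1,\ldots,m\}$, of the spaces of operators
$$B\big((df_i)_{i\in I}\big)\prod_{i\notin I}f_i,$$
where $B$ is an invariant operator on $|I|$ forms (a constant if $I$ is empty). The highest order which occurs is $m(m+1)/2$.
\end{corollary}

\begin{proof}
Part (1) follows from Lemma \ref{symbol} and Theorem \ref{forms} with $\nu=(1,\ldots,1)$. For (2), note that $K[X]=K\oplus XK[X]$ as an $L_+$-module, and the differential identifies the second summand with $K[X]\,dX$. The highest order for a subset with $k$ elements is $k+k(k-1)/2$.
\end{proof}

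This classification is constructive. In (1), the values of $\varphi$ on the descent monomials may be chosen freely, and (\ref{Y}) determines all other values recursively. The operator of highest order in (2) is the Wronskian of $df_1,\ldots,df_m$.

\begin{remark}
The largest order of an invariant operator with $m$ arguments between densities on a curve thus lies between $m(m+1)/2$ and $m(3m-1)/2$. We do not know its exact value for general $m$.
\end{remark}

\section{The hit problem and jet differentials}
\label{hit}

Hivert and Thi\'ery \cite{HT} consider the operators
$$P_k=\sum_{i=1}^m z_i^k\,(1+q\theta_i),\qquad k\geq1,$$
which deform multiplication by the power sums. The graded dual of $R/\sum_kP_kR$ is the space of \emph{$q$-harmonic polynomials}, the common kernel of the operators $\sum_i(\del_i^k+q\,z_i\del_i^{k+1})$.

\begin{corollary}
\label{HTconj}
Suppose that $q\in K$ is not of the form $-a/b$ with integers $1\leq a\leq m$ and $b\geq a$. Then $R/\sum_kP_kR$ has a basis of descent monomials. As graded $S_m$-modules, both this quotient and the space of $q$-harmonic polynomials are isomorphic to the coinvariant algebra.
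\end{corollary}

\begin{proof}
The case $q=0$ is classical \cite{GS}. For $q\neq0$ put $\nu_i=q^{-1}$. The assumption on $q$ is then that of Theorem \ref{forms}. The operator $G=\prod_i(1+q\theta_i)$ commutes with $S_m$ and multiplies each monomial by a non-zero scalar. We have
$$G\circ z_i^k(1+q\theta_i)=(1+q\theta_i)\circ z_i^k\circ G,$$
so $GP_k=qE_kG$. Hence $G$ induces an isomorphism of $R/\sum_kP_kR$ with $Q(\nu)$. The claim on harmonic polynomials follows, since representations of $S_m$ are self-dual.
\end{proof}

In Wood's terminology \cite{W1, W2}, a polynomial is \emph{hit} if it lies in the sum of the images of the operators $\sum_i z_i^{k+1}\del_i$, $k\geq1$.

\begin{corollary}
\label{Wood}
The quotient of $z_1\cdots z_mR$ by the hit polynomials it contains is the coinvariant algebra, as a graded $S_m$-module, with degrees shifted by $m$. Every homogeneous polynomial in $R$ of degree greater than $m(m+1)/2$ is hit.
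\end{corollary}

\begin{proof}
Wood's operators preserve the set of variables occurring in a monomial. The summand of $R$ in which all variables occur is $z_1\cdots z_mR$, and division by $z_1\cdots z_m$ turns these operators into the $P_k$ with $q=1$. The other summands are of the same kind, with fewer variables.
\end{proof}

\begin{remark}
There are finer versions of these conjectures, which ask for a basis of staircase monomials and for the exact list of exceptional values of $q$. We do not prove those.
\end{remark}

Let us turn to jet differentials. Consider the polynomials in the derivatives $f_a^{(k)}(0)$, $1\leq a\leq N$, $k\geq1$, of a formal curve $f$ in $\Aff^N$. Assign weight $k$ to $f_a^{(k)}(0)$. Demailly's algebra $\mathcal E$ \cite{De} consists of the polynomials invariant under all reparametrizations $X\mapsto X+c_2X^2+\ldots$. We put no bound on $k$.

Let $F$ be the space of linear forms on $\Aff^N$, and let $\mathbb S_\alpha$ be the Schur functor of a partition $\alpha$. The major index of a standard Young tableau is the sum of those $i$ for which $i+1$ lies in a lower row than $i$.

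\begin{corollary}
The multiplicity of the $GL_N$-module $\mathbb S_\alpha F\neq0$ in the component of $\mathcal E$ of weight $p$ is the number of standard tableaux of shape $\alpha$ with major index $p-|\alpha|$. In particular, the part of $\mathcal E$ of polynomial degree $m$ is isomorphic to $F^{\otimes m}$ and has dimension $N^m$.
\end{corollary}

\begin{proof}
The group of reparametrizations is prounipotent with Lie algebra the completion of $L_1$, so its invariants are those of $L_1$. The derivatives of $f$ are the coordinates of the $N$-tuple of $1$-forms $df$. By polarization, the component of $\mathcal E$ of degree $m$ and weight $m+d$ is
$$\big(F^{\otimes m}\otimes Q(1,\ldots,1)_d^*\big)^{S_m}.$$
By the theorem of Lusztig and Stanley \cite{St}, the multiplicity of the Specht module of shape $\alpha$ in degree $d$ of the coinvariant algebra is the number of standard tableaux of shape $\alpha$ with major index $d$. Now apply Theorem \ref{forms} and Schur-Weyl duality.
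\end{proof}

\section{An invariant operator which obstructs embeddings}

A \emph{Wronskian Lie algebra} is a commutative algebra with a derivation, equipped with the bracket $[u,v]=uv'-u'v$. It satisfies all identities of $\Der K[X]$, since a differential polynomial which vanishes on $K[X]$ is zero. Among them is the standard identity of degree five,
$$\sum_{\pi\in S_4}\operatorname{sgn}(\pi)\,[u_{\pi(1)},[u_{\pi(2)},[u_{\pi(3)},[u_{\pi(4)},v]]]]=0 .$$
The embedding problem asks whether every Lie algebra with this identity embeds in a Wronskian Lie algebra. This was proved by Razmyslov for simple algebras, and by Pogudin and Razmyslov for semiprime ones; see \cite{PR}.

\begin{theorem}
There is a finite-dimensional nilpotent Lie algebra with five generators which satisfies all identities of $\Der K[X]$ and does not embed in any Wronskian Lie algebra.
\end{theorem}

\begin{proof}
Let $\mathcal F$ be the Lie subalgebra generated by $y_0,\ldots,y_4$ in the algebra of differential polynomials in these variables. In this proof the index $i$ runs through $1,2,3,4$ cyclically. Put
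$$r_i=[[y_i,y_{i+1}],y_0].$$
Let $\mathfrak g$ be the quotient of $\mathcal F$ by the Lie ideal generated by $r_1,\ldots,r_4$ and all brackets of length $6$. It is nilpotent and satisfies the identities of $\Der K[X]$.

We encode a multilinear monomial $\prod y_j^{(a_j)}$ by its symbol $\prod t_j^{a_j}$. The symbol of $[y_j,y_k]$ is $t_k-t_j$, and that of the Wronskian $\Wr(y_j,y_k,y_l)$ is $(t_k-t_j)(t_l-t_j)(t_l-t_k)$. Comparing symbols, we find that the alternating sum of $[u_1,[u_2,[u_3,v]]]$ over the permutations of $u_1,u_2,u_3$ equals $-2\Wr(u_1,u_2,u_3)\,v$. Hence the invariant operator
$$B=\Wr(y_0,y_1,y_3)\,[y_2,y_4]-\Wr(y_0,y_2,y_4)\,[y_1,y_3]$$
belongs to $\mathcal F$.

The symbol of $r_i$ is $c_i-c_{i+1}$, where $c_i=t_i^2-t_0t_i$. We have the identity
\begin{equation}
\label{B}
B=\sum_{i=1}^4 r_i\,\big(y_{i+2}''\,y_{i+3}-y_{i+2}'\,y_{i+3}'+y_{i+2}\,y_{i+3}''\big),
\end{equation}
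since both sides have the symbol
$$(t_3-t_1)(t_4-t_2)\big(t_1t_3-t_2t_4+t_0(t_2+t_4-t_1-t_3)\big).$$
By (\ref{B}), every homomorphism from $\mathfrak g$ to a Wronskian Lie algebra kills $B$. It remains to show that $B\neq0$ in $\mathfrak g$.

Suppose otherwise. Since $B$ is multilinear, there are scalars $\alpha_i,\gamma_i$ with
$$B=\sum_{i=1}^4\Big(\alpha_i\,[[r_i,y_{i+2}],y_{i+3}]+\gamma_i\,[[r_i,y_{i+3}],y_{i+2}]\Big).$$
Subtract this from (\ref{B}) and pass to symbols. With $s_i=t_0+t_i+t_{i+1}$ we get
\begin{equation}
\label{syz}
\sum_{i=1}^4(c_i-c_{i+1})\,\psi_i=0,
\end{equation}
where
\begin{align*}
\psi_i=t_{i+2}^2-t_{i+2}t_{i+3}+t_{i+3}^2
&-\alpha_i(t_{i+2}-s_i)(t_{i+3}-t_{i+2}-s_i)\\
&-\gamma_i(t_{i+3}-s_i)(t_{i+2}-t_{i+3}-s_i).
\end{align*}

Take a point with $t_0=1$ and $t_1,\ldots,t_4\in\{0,1\}$. There all $c_i$ vanish and $\del c_i/\del t_i=\pm1$. Differentiating (\ref{syz}) with respect to $t_1,\ldots,t_4$, we see that $\psi_1=\psi_2=\psi_3=\psi_4$ at this point.

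For $(t_1,\ldots,t_4)=(1,0,0,0)$ we have $\psi_3=1$ and $\psi_1=-4(\alpha_1+\gamma_1)$. For $(t_1,\ldots,t_4)=(1,1,0,0)$ we have $\psi_3=1$ and $\psi_1=-9(\alpha_1+\gamma_1)$. These conditions are incompatible, so $B\neq0$ in $\mathfrak g$.
\end{proof}

\end{document}
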